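# Fibonacci exponents and stable limit laws for coupled stochastic Burgers equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $N$ conserved fields in one dimension, evolving by coupled stochastic Burgers equations that leave white noise invariant. Suppose that the fields travel at distinct velocities and that no field is coupled to its own square. Mode-coupling theory predicts that the dynamical exponent of each field is one of the Fibonacci ratios $2,\frac32,\frac53,\frac85,\dots$ or the golden mean. We prove this for every such system, at any fixed strength of the nonlinearity, and we find the exponents with which the Green–Kubo integrals diverge. When the nonlinearity vanishes as an arbitrarily small power of the length scale, we also prove that the correlation functions converge to explicit stable laws. Both results rest on a resolvent estimate, proved by induction on scales.

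## 1. Introduction

Energy spreads faster than diffusively in many one-dimensional lattices that conserve momentum. Chains of Fermi–Pasta–Ulam type are the standard example; see [16] for a recent review. One would like to know how fast a localized excess of a conserved quantity spreads, and which probability law describes its shape.

Stable laws have been derived for dynamics that are linear or nearly so. The kinetic limit of a harmonic chain with conservative noise is a linear Boltzmann equation [2]. Jara, Komorowski and Olla [13] proved stable limit theorems for additive functionals of Markov chains, and deduced that this equation scales to the fractional heat equation of a $3/2$-stable process. An analytic proof is given in [17]. The index $3/2$ was later obtained directly from noisy harmonic chains [4, 14]. It persists under anharmonic perturbations that vanish with the scale [5].

For nonlinear systems, the accepted physical description is nonlinear fluctuating hydrodynamics [20, 22]. The normal modes $\phi_1,\dots,\phi_N$ of the conserved fields are taken to obey

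$$
\partial_t\phi_a+\partial_x\Big(v_a\phi_a+\varepsilon\sum_{b,c}G_{abc}\phi_b\phi_c-D_a\partial_x\phi_a+\sqrt{2D_a}\,\dot W_a\Big)=0, \tag{1.1}
$$

with independent space-time white noises $\dot W_a$. A wave of mode $a$ with wave number $k$ is expected to relax in time $|k|^{-z_a}$. If $G_{aaa}\ne0$, one expects the Kardar–Parisi–Zhang (KPZ) value $z_a=3/2$.

Otherwise mode $a$ is damped by the squares of the other modes. Mode $b$ crosses one wavelength of the wave in time $1/|k|$. The waves of mode $b$ that live this long have wave numbers up to $|k|^{1/z_b}$, and they produce a damping rate $k^2\cdot|k|^{1/z_b}\cdot|k|^{-1}$. This suggests

$$
z_a=\min\big\{2,\ 1+1/z_b:\ b\in I_a\big\},\qquad I_a:=\{b:G_{abb}\ne0\}. \tag{1.2}
$$

The solutions of (1.2) are ratios of Fibonacci numbers or the golden mean $\varphi=(1+\sqrt5)/2$, and the corresponding peaks should be stable densities. The golden-mean case was predicted in [19, 21], and the whole family by Popkov, Schadschneider, Schmidt and Schütz [18]. Their derivation uses the one-loop mode-coupling approximation.

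For a single field, the exponent $3/2$ is a theorem [1]. For systems with several conservation laws, Doyon [10] obtained bounds matching the Fibonacci values under clustering assumptions on space-time correlations. The resolvent method of Landim, Quastel, Salmhofer and Yau [15] needs no such assumptions, and it has been applied to an anharmonic chain with noise [3]. In one dimension it gave upper and lower bounds with different powers. It has been sharp where the anomaly is logarithmic [7, 23]. To our knowledge, the recursion (1.2) has not been established beyond its first step $2\mapsto3/2$ in any nonlinear model.

We prove (1.2) for every system (1.1) with symmetric $G$, distinct velocities and no self-couplings. Theorem 2.2 determines the relaxation times and the Green–Kubo exponents at any fixed coupling. Theorem 2.4 identifies the shape of each peak as a stable law, with explicit constants, when $\varepsilon$ vanishes as an arbitrarily small power of the length scale. Every Fibonacci index occurs, already in a system of two fields.

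The proofs use the Wiener chaos representation of the generator, as in [7, 12, 15]. The transport terms $v_a$ destroy the monotonicity of the truncated resolvents on which [7, 15] rely. We replace it by an a priori estimate, Proposition 4.1, in a norm whose weight is the predicted damping rate plus the distance from resonance. Such weights are familiar from dispersive equations [6], and recovering dissipation from the antisymmetric part of a generator is the idea of hypocoercivity [9]. The new point is that the resolvent equation bounds each chaos coefficient by coefficients with polynomially larger weight. After finitely many steps the weight is within a small power of the bare viscous one. Section 6 adapts the replacement argument of [8].

Two things are not proved. Modes with $G_{aaa}\neq0$, such as the sound modes of a generic anharmonic chain, are excluded. At fixed coupling we determine the exponents but not the shapes of the peaks.

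## 2. Preliminaries and statements of the main results

### 2.1. Some preliminaries on stable laws

Let $\alpha\in(1,2)$, and let $c_+,c_-\ge0$ be not both zero. Using principal branches, put

$$
\psi(\xi)=-c_+(i\xi)^\alpha-c_-(-i\xi)^\alpha . \tag{2.1}
$$

Then $e^{-\psi(\xi)}=\mathbb E e^{-i\xi Z}$ for a centered $\alpha$-stable variable $Z$. Its Lévy measure has density proportional to $c_\pm|x|^{-1-\alpha}$ on $\pm x>0$. These are the laws of type II in [13]. We regard $\psi(\xi)=D\xi^2$, with $D>0$, as the case $\alpha=2$. In all cases $\psi(-\xi)=\overline{\psi(\xi)}$ and $\operatorname{Re}\psi(\xi)=|\xi|^\alpha\operatorname{Re}\psi(1)$, with $\operatorname{Re}\psi(1)>0$.

### 2.2. The Markov process

We make the following assumption throughout.

**Condition 2.1.** The velocities $v_a$ are pairwise distinct and the viscosities $D_a$ are positive. The real tensor $G_{abc}$ is symmetric in its three indices, and $G_{aaa}=0$ for every $a$.

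Symmetry of $G$ is the usual trilinear condition for the invariance of white noise [11]. It does not restrict the entries $G_{abb}$, $b\ne a$, which are the only ones that enter (1.2).

We consider (1.1) on a circle of length $\ell$, with a Fourier cutoff $\Lambda\ge1$ and with $\varepsilon\in(0,1]$. Let

$$
\mathbb K=\{k\in\tfrac{2\pi}{\ell}\mathbb Z:\ 0<|k|\le\Lambda\},\qquad \phi_a(x)=\ell^{-1/2}\sum_{k\in\mathbb K}e^{ikx}\hat\phi_a(k),\qquad \hat\phi_a(-k)=\overline{\hat\phi_a(k)}.
$$

The dynamics is

$$
\begin{aligned}
d\hat\phi_a(k)={}&-(iv_ak+D_ak^2)\hat\phi_a(k)\,dt+\sqrt{2D_a}\,|k|\,dW_a(k)\\
&-\frac{i\varepsilon k}{\sqrt\ell}\sum_{b,c}G_{abc}\sum_{\substack{q,q'\in\mathbb K\\ q+q'=k}}\hat\phi_b(q)\hat\phi_c(q')\,dt .
\end{aligned}\tag{2.2}
$$

The $W_a(k)$ are standard complex Brownian motions, independent apart from the relation $W_a(-k)=\overline{W_a(k)}$.

The transport and quadratic terms form a divergence-free vector field. By the symmetry of $G$, this field preserves $|\phi|^2=\sum_{a,k}|\hat\phi_a(k)|^2$. Hence the diffusion (2.2) does not explode, and the standard Gaussian measure $\pi$, with $\mathbb E|\hat\phi_a(k)|^2=1$, is invariant. We always start from $\pi$. All our estimates are uniform in $\Lambda$ and in large $\ell$, so they pass to any limit of the correlation functions in which the cutoffs are removed.

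The structure function of mode $a$ is

$$
S_a(k,t)=\mathbb E\big[\hat\phi_a(k,t)\,\overline{\hat\phi_a(k,0)}\big].
$$

Let $J_a$ be the function $\ell^{-1/2}\sum_{b,c}G_{abc}\int\phi_b\phi_c\,dx$ minus its mean. The Green–Kubo integral is

$$
\kappa_a(\lambda)=D_a+\varepsilon^2\int_0^\infty e^{-\lambda t}\,\mathbb E[J_a(t)J_a(0)]\,dt .
$$

### 2.3. The result at fixed coupling

The right-hand side of (1.2) is a contraction of $[3/2,2]^N$, so (1.2) has a unique solution $(z_a)$ there. Put

$$
r_0=2,\qquad r_{j+1}=1+1/r_j .
$$

These are the ratios $2,\frac32,\frac53,\frac85,\dots$ of consecutive Fibonacci numbers. They are distinct and converge to $\varphi$.

Starting from $a$, pass repeatedly to a minimizing $b$ in (1.2). If this reaches a mode with $I_b=\emptyset$ after $j$ steps, then $z_a=r_j$. If it never stops, then $z_a=\varphi$.

Since $G$ is arbitrary, we may take $\varepsilon=1$ in the first theorem.

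**Theorem 2.2.** *Assume Condition 2.1 and let $\varepsilon=1$. Fix $\delta\in(0,\frac12)$ and $p\ge2$. There are $k_0,\lambda_0>0$, depending only on $\delta,p,v,D,G$, such that the following hold for every mode $a$ and every $\Lambda\ge1$.*

*(i) If $k\in\mathbb K$, $|k|\le k_0$ and $\ell\ge|k|^{-p}$, then*

$$
|e^{iv_akt}S_a(k,t)-1|\le\delta\qquad\text{for }0\le t\le|k|^{-z_a+\delta}.
$$

*(ii) Under the same conditions,*

$$
|k|^{-z_a+\delta}\le\int_0^{|k|^{-p}}|S_a(k,t)|^2\,dt\le|k|^{-z_a-\delta}.
$$

*(iii) If $0<\lambda\le\lambda_0$ and $\ell\ge1/\lambda$, then*

$$
\lambda^{-(2-z_a)+\delta}\le\kappa_a(\lambda)\le\lambda^{-(2-z_a)-\delta}.
$$

**Remark.** The Laplace transform of $\mathbb E\big(\int_0^tJ_a(s)\,ds\big)^2$ equals $2\lambda^{-2}(\kappa_a(\lambda)-D_a)$. So if $I_a\ne\emptyset$, the variance of this additive functional grows like $t^{3-z_a+o(1)}$ in the sense of Laplace transforms.

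### 2.4. The stable limit laws

We now let $\varepsilon\to0$ and observe the system on the length scale $\varepsilon^{-m}$. The number $m>0$ is fixed but may be arbitrarily large. The relevant time scale is $\varepsilon^{-g_a(m)}$, where $g_a(m)=2m$ for $m\le4$ and

$$
g_a(m)=\min\big\{2m,\ 2+m+g_b^{-1}(m):\ b\in I_a\big\}. \tag{2.3}
$$

Suppose the functions $g_b$ are known up to some $m_0\geq4$ and have slopes in $[3/2,2]$. Then their inverses are known up to $3m_0/2$, and (2.3) extends each $g_a$ that far, again with slopes in $[3/2,2]$. So (2.3) defines continuous, increasing, piecewise linear functions on $\mathbb R$.

We define the *depth* of $m$ for mode $a$ recursively.

- The depth is $0$ if the minimum in (2.3) is attained only by $2m$.
- The depth is $j+1$ if the minimum is not attained by $2m$ and, for each minimizing $b$, the number $m'=g_b^{-1}(m)$ has depth $j$ for mode $b$.

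The number $m'=g_a(m)-m-2$ is the same for all minimizing $b$.

**Lemma 2.3.** *Every $m>0$ outside a countable set has a depth $j$ for mode $a$, and then $|r_j-z_a|\le8/m$. If $z_a\ne\varphi$, every sufficiently large $m$ has a depth $j$, and $r_j=z_a$.*

*Proof.* Put $h_0(m)=2m$ and $h_{j+1}(m)=2+m+h_j^{-1}(m)$. Then $h_j$ is affine with slope $r_j$, and $h_j(0)\in[0,2]$. Induction over the ranges $0<m\le4(3/2)^i$ gives three facts.

1. We have $g_a(m)=h_j(m)$ for some $j$. This holds with $j$ equal to the depth when the depth exists.
2. If only one $j$ satisfies this equality, then $m$ has depth $j$.
3. We have $|g_a(m)-z_am|\le6$, because $2+\frac23\cdot6=6$.

Distinct $h_j$ meet in countably many points in total. The equality $g_a(m)=h_j(m)$ forces $|r_j-z_a|\le8/m$. Finally, each $r_j$ is an isolated point of $\{r_0,r_1,\dots\}$. $\square$

If $m$ has depth $0$ for mode $a$, put $\psi_{a,m}(\xi)=D_a\xi^2$. If it has depth $j+1$, put $\beta=r_j$ and

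$$
\psi_{a,m}(\xi)=\frac{2\xi^2}{\beta\sin(\pi/\beta)}\sum_{b}G_{abb}^2\,\big[2\operatorname{Re}\psi_{b,m'}(1)\big]^{-1/\beta}\,\big[i(v_b-v_a)\xi\big]^{1/\beta-1}, \tag{2.4}
$$

where the sum is over the minimizing $b$ in (2.3). This function has the form (2.1) with $\alpha=r_{j+1}$. Each $b$ contributes jumps in the direction of $v_b-v_a$.

**Theorem 2.4.** *Assume Condition 2.1, and let $m>0$ have depth $j$ for mode $a$. Let $\varepsilon\to0$, with $\ell\ge\varepsilon^{-3m}$ and $\Lambda\ge1$ otherwise arbitrary. Let $k\in\mathbb K$ satisfy $\varepsilon^{-m}k\to\xi\ne0$, and put $t=\varepsilon^{-g_a(m)}\tau$. Then, locally uniformly in $\tau\ge0$,*

$$
e^{iv_akt}S_a(k,t)\longrightarrow e^{-\tau\psi_{a,m}(\xi)} .
$$

*The limit is the Fourier transform of a stable law of index $r_j$. For large $m$ this index equals $z_a$ if $z_a\ne\varphi$. If $z_a=\varphi$, it tends to $\varphi$ as $m\to\infty$.*

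## 3. An application: superdiffusion in three model systems

**Two fields and the golden mean.** Let $N=2$, $G_{122}\ne0$ and $G_{211}\ne0$. Then $z_1=z_2=\varphi$. By Theorem 2.2, at every fixed coupling both modes relax in time $|k|^{-\varphi+o(1)}$, and

$$
\kappa_1(\lambda),\ \kappa_2(\lambda)=\lambda^{-(3-\sqrt5)/2+o(1)} .
$$

At weak coupling the golden mean is approached through a sequence of crossovers. Put $m_0=4$, $m_1=8$ and $m_{j+1}=2+m_j+m_{j-1}$. By (2.3), $g_a(m_j)=m_{j+1}$, and every $m\in(m_{j-1},m_j)$ has depth $j$. Theorem 2.4 gives the following limit laws.

| Range of $m$ | $(0,4)$ | $(4,8)$ | $(8,14)$ | $(14,24)$ | $(24,40)$ | $\cdots$ |
|---|---|---|---|---|---|---|
| Stable index | $2$ | $3/2$ | $5/3$ | $8/5$ | $13/8$ | $\cdots$ |

**The Fibonacci chain.** Let $I_1=\emptyset$ and $I_{a+1}=\{a\}$. Then $z_a=r_{a-1}$, so every Fibonacci ratio occurs as an exponent at fixed coupling. The Green–Kubo integrals of modes $2,3,4,\dots$ diverge with exponents $\frac12,\frac13,\frac25,\dots$. For every $m>8$, the peak of mode $3$ converges to a totally asymmetric $5/3$-stable law. The index $5/3$ is also the one predicted for the heat peak of a generic anharmonic chain [20], where the driving modes are of KPZ type.

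**Heat and sound.** Take three modes $-,0,+$ with velocities $-v,0,v$. Let $D_\pm=D$, $I_\pm=\emptyset$ and $G_{0++}=-G_{0--}=G\neq0$. This is the pattern of diagonal couplings for a chain with an even potential at zero pressure [20]. Then $z_0=3/2$, and for $m>4$,

$$
\psi_{0,m}(\xi)=G^2(vD)^{-1/2}|\xi|^{3/2}.
$$

This is the symbol of the fractional heat equation in [13]. If instead $I_\pm=\{0\}$, all three exponents equal $\varphi$.

## 4. A resolvent estimate

Throughout, $\lambda\in(0,\frac12]$, $\omega\in\mathbb R$ and $\ell\ge1/\lambda$. We write

$$
\mathsf l=\log(1/\lambda),\qquad \nu=\min_{a\ne b}|v_a-v_b|.
$$

Constants in $\lesssim$ and $\asymp$ may depend on $v,D,G$, on fixed exponents, and on a bound for the number of particles, defined below. They do not depend on $\varepsilon,\lambda,\omega,\ell,\Lambda$.

### 4.1. The generator

A *particle* is a pair $(a,k)$ with $k\in\mathbb K$. A *configuration* $\eta$ is a finite multiset of particles. The normalized Wick products of the $\hat\phi_a(k)$, $(a,k)\in\eta$, form an orthonormal basis of the complex space $L^2(\pi)$. We identify a function $u$ with its coefficients $u(\eta)$, and put $\langle f,u\rangle=\sum_\eta\overline{f(\eta)}u(\eta)$.

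For a positive weight $W$, let $\|u\|_W^2=\sum_\eta W(\eta)|u(\eta)|^2$. Let $\Pi_n$ be the projection on configurations with at most $n$ particles. Define

$$
D(\eta)=\lambda+\sum_{(a,k)\in\eta}D_ak^2,\qquad \Omega(\eta)=\omega+\sum_{(a,k)\in\eta}v_ak .
$$

Let $\mathsf a_{a,k}=\partial/\partial\hat\phi_a(k)$. Multiplication by $\hat\phi_a(k)$ is the operator $\mathsf a^*_{a,k}+\mathsf a_{a,-k}$. Substituting this into the generator $\mathcal L$ of (2.2) gives, on polynomials,

$$
\lambda+i\omega-\mathcal L=D+i\Omega+A-A^*,\qquad A=\frac{i\varepsilon}{\sqrt\ell}\sum G_{abc}\,(q+q')\,\mathsf a^*_{b,q}\mathsf a^*_{c,q'}\mathsf a_{a,q+q'} . \tag{4.1}
$$

The terms with three annihilation operators cancel, because $G$ is symmetric and their wave numbers sum to zero. The terms with two annihilation operators give $-A^*$ after symmetrization.

A *transition* $\eta\to\eta'$ replaces one particle $(a,k)$ of $\eta$ by two particles $(b,q)$ and $(c,k-q)$, where $G_{abc}\ne0$. We call $\eta$ a *parent* of $\eta'$, and $\eta'$ a *child* of $\eta$. A configuration with at most $n$ particles has at most $Nn^2$ parents.

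The matrix entry $A(\eta',\eta)$ vanishes unless $\eta\to\eta'$ is a transition, and then $|A(\eta',\eta)|\asymp\varepsilon|k|\ell^{-1/2}$. If the two new particles are distinct and absent from $\eta$, then

$$
|A(\eta',\eta)|^2=4\varepsilon^2k^2G_{abc}^2\,\eta(a,k)/\ell, \tag{4.2}
$$

where $\eta(a,k)$ is the multiplicity of $(a,k)$ in $\eta$.

For a polynomial $f$, let $u=\int_0^\infty e^{-(\lambda+i\omega)t}e^{t\mathcal L}f\,dt$. Then

$$
(D+i\Omega)u+Au-A^*u=f\ \text{ at every }\eta,\qquad \|u\|_D^2\le\operatorname{Re}\langle f,u\rangle . \tag{4.3}
$$

The equation follows by pairing with polynomials. These lie in the domain of $\mathcal L^*$, which generates (2.2) with the signs of $v$ and $G$ reversed.

For the inequality, note that $u$ is smooth by ellipticity. Multiply the resolvent equation by $\bar u\,\chi(|\phi|/s)^2$, where $\chi$ is a smooth cutoff, and integrate against $\pi$. The antisymmetric part of $\mathcal L$ commutes with radial cutoffs, so it does not contribute to the real part. Letting $s\to\infty$ gives the inequality.

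### 4.2. The weights

We assign a *rate* $\gamma_a(k)$ to each particle. If $\varepsilon=1$, put $\gamma_a(k)=\max\{k^2,|k|^{z_a}\}$. If $\varepsilon<1$, put $\gamma_a(\pm\varepsilon^m)=\varepsilon^{g_a(m)}$ for $m\in\mathbb R$. Let $\gamma_b^{-1}$ be the inverse of $\gamma_b$ on $(0,\infty)$. By (1.2) and (2.3), in both cases

$$
\gamma_a(k)=\max\{k^2,\ \varepsilon^2|k|\,\gamma_b^{-1}(|k|):\ b\in I_a\}. \tag{4.4}
$$

Moreover,

$$
s^{3/2}\le\frac{\gamma_a(sk)}{\gamma_a(k)}\le s^2\quad(s\ge1),\qquad k^2\le\gamma_a(k)\le\max\{k^2,\varepsilon^2|k|^{3/2}\}. \tag{4.5}
$$

Comparison with integrals gives the following bounds, for $Y>0$, $y\in\mathbb R$ and $b\ne c$:

$$
\frac1\ell\sum_{q\in\mathbb K}\frac1{Y+\gamma_b(q)}\lesssim\frac{\gamma_b^{-1}(Y)}{Y},\qquad
\frac1\ell\sum_{q\in\mathbb K}\frac1{\lambda+q^2+|y+(v_b-v_c)q|}\lesssim\mathsf l . \tag{4.6}
$$

The second bound uses $\ell\ge1/\lambda$. Define

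$$
\Gamma(\eta)=\max\Big\{\lambda,\ \max_{(a,k)\in\eta}\gamma_a(k)\Big\},\qquad X(\eta)=\Gamma(\eta)+|\Omega(\eta)| .
$$

Note that $D\lesssim\Gamma\le X$. The following estimate says that the resolvent is bounded as if each particle were damped at its predicted rate.

**Proposition 4.1.** *For every $n\ge1$ and $\delta>0$, and every $f$ with $f=\Pi_nf$,*

$$
\|\Pi_nu\|_X\lesssim\lambda^{-\delta}\,\|f\|_{1/X}.
$$

### 4.3. Bounds on transitions

Let $\mathcal T$ be a set of transitions from configurations with a bounded number of particles. Put

$$
\rho_{\mathcal T}(\eta)=\sum_{\eta':\,(\eta\to\eta')\in\mathcal T}\frac{|A(\eta',\eta)|^2}{X(\eta')} .
$$

Let $A_{\mathcal T}$ be any matrix supported on $\mathcal T$ whose entries are bounded in modulus by those of $A$. Since the number of parents is bounded, the Cauchy–Schwarz inequality gives

$$
\|A_{\mathcal T}w\|_{1/X}^2\lesssim\sum_\eta\rho_{\mathcal T}(\eta)\,|w(\eta)|^2 . \tag{4.7}
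$$

Thus, if $\rho_{\mathcal T}\le s^2X$, then $A_{\mathcal T}$ has norm $\lesssim s$ from $\|\cdot\|_X$ to $\|\cdot\|_{1/X}$. By duality, so does $A_{\mathcal T}^*$.

**Lemma 4.2.** *Fix $(a,k)\in\eta$, modes $b,c$ with $G_{abc}\neq0$, and $M\ge1$. Let $\rho$ be the contribution to $\rho_{\mathcal T}(\eta)$ of the transitions that replace $(a,k)$ by $(b,q),(c,k-q)$, summed over $q$.*

*(I) If $b\ne c$, then $\rho\lesssim\varepsilon^2k^2\,\mathsf l$.*

*(II) If $b=c$ and $|\Omega(\eta)|>\nu|k|/2$, then $\rho\lesssim\varepsilon^2X(\eta)$. The bound improves by a factor $M^{-1}$ if only children with $X(\eta')\ge MD(\eta')$ are counted.*

*(III) If $b=c$ and $|\Omega(\eta)|\le\nu|k|/2$, then $|\Omega(\eta')|\asymp|k|$ and*

$$
\rho\lesssim\varepsilon^2|k|\,\gamma_b^{-1}(|k|)\le\gamma_a(k).
$$

*The bound improves by a factor $M^{-1/3}$ if only children with $\max\{\gamma_b(q),\gamma_b(k-q)\}\notin[\,|k|/M,\ M|k|\,]$ are counted.*

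*Proof.* In all cases $\rho\lesssim\varepsilon^2k^2\ell^{-1}\sum_qX(\eta')^{-1}$.

(I) Here $\Omega(\eta')$ is an affine function of $q$ with slope $v_b-v_c$, and $\Gamma(\eta')\gtrsim\lambda+q^2$. Apply the second bound in (4.6).

(II) We have $X(\eta')\gtrsim D(\eta')\gtrsim q^2+k^2$ and $\ell^{-1}\sum_q(q^2+k^2)^{-1}\lesssim1/|k|$. Hence $\rho\lesssim\varepsilon^2|k|\lesssim\varepsilon^2X(\eta)$. The restriction on the children improves the lower bound for $X(\eta')$ by the factor $M$.

(III) Since $G_{aaa}=0$, we have $b\ne a$. Hence $\Omega(\eta')=\Omega(\eta)+(v_b-v_a)k$ has modulus comparable to $|k|$, and $X(\eta')\gtrsim|k|+\gamma_b(q)$. The first claim follows from (4.6) and (4.4).

The children with $\gamma_b(q)<|k|/M$ have $|q|\le M^{-1/2}\gamma_b^{-1}(|k|)$ by (4.5). Counting them gains $M^{-1/2}$. The children whose larger new rate exceeds $M|k|$ have $X(\eta')\gtrsim M|k|+\gamma_b(q)$. For them, apply (4.6) with $Y=M|k|$ and use $\gamma_b^{-1}(M|k|)\le M^{2/3}\gamma_b^{-1}(|k|)$. $\square$

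In particular, on boundedly many particles, the matrices $A$, $A^*$ and their entrywise absolute values have norm $\lesssim\mathsf l^{1/2}$ from $\|\cdot\|_X$ to $\|\cdot\|_{1/X}$.

### 4.4. Induction on scales

Put

$$
B=\|u\|_D+\|f\|_{1/X},\qquad y_n(\theta)=\|\mathbf 1_{\{X\ge\theta\}}\Pi_nu\|_X .
$$

We first record a crude bound:

$$
y_n(0)\lesssim\lambda^{-2}B . \tag{4.8}
$$

Indeed, $X\lesssim\lambda^{-1}|D+i\Omega|$, so $y_n(0)\lesssim\lambda^{-1}\|\Pi_n(D+i\Omega)u\|_{1/X}$. The argument for (4.7), with $D$ in place of $X$, shows that $A$ and $A^*$ have norm $\lesssim\lambda^{-1/4}$ from $\|\cdot\|_D$ to $\|\cdot\|_{1/D}$. Since $D\lesssim X$, the bound (4.8) follows from (4.3).

**Lemma 4.3.** *Let $L$ exceed a constant depending on $n,v,D,G$. Let $2\le M\le L^{1/2}$ and $\theta>0$. Then*

$$
y_n(\theta)\lesssim\mathsf l^{1/2}\Big[LB+M^{-1/6}\,y_{n+2}(0)+M^{1/2}\,y_{n+2}(L^{1/3}\theta)\Big].
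$$

*The last term can be omitted if $\theta\ge1$.*

*Proof.* We divide the configurations with at most $n$ particles and $X\ge\theta$ into three sets.

*Step 1: the set $\mathcal O$ on which $X>M\Gamma$.* Here $|D+i\Omega|\ge X/2$, so (4.3) gives

$$
\|\mathbf 1_{\mathcal O}u\|_X\le2\|f\|_{1/X}+2\|\mathbf 1_{\mathcal O}(A-A^*)u\|_{1/X}.
$$

The part of $u$ supported on $\{X\le MD\}$ has $X$-norm at most $M^{1/2}B$. It contributes $\lesssim(\mathsf lM)^{1/2}B$.

The rest of $u$ enters through transitions with one end in $\mathcal O$ and the other in $\{X>MD\}$. Both ends then satisfy $X\gtrsim MD$. We apply Lemma 4.2 to these transitions.

- In case (I), $\rho\lesssim\mathsf l\,D(\eta)\lesssim\mathsf l\,X(\eta)/M$.
- In case (II), $\rho\lesssim X(\eta)/M$.
- In case (III) with the parent in $\mathcal O$, $\rho\lesssim\gamma_a(k)\le X(\eta)/M$.
- In case (III) with the child in $\mathcal O$, we have $\Gamma(\eta')\le2|\Omega(\eta')|/M\lesssim|k|/M$. Hence $\rho\lesssim M^{-1/3}X(\eta)$.

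So the rest of $u$ contributes $\lesssim\mathsf l^{1/2}M^{-1/6}y_{n+1}(0)$.

*Step 2: the set on which $X\le M\Gamma$ and $\Gamma\le LD$.* Here $X\le L^2D$, so this set contributes at most $LB$.

*Step 3: the set $\mathcal C$ on which $X\le M\Gamma$ and $\Gamma>LD$.* Let $\eta\in\mathcal C$. Since $D\geq\lambda$, there is a particle $(a,k)\in\eta$ with $\Gamma(\eta)=\gamma_a(k)>LD_ak^2>k^2$. By (4.4) and (4.5), there is $b\in I_a$ with

$$
\Gamma(\eta)=\varepsilon^2|k|Q\le|k|^{3/2},\qquad Q:=\gamma_b^{-1}(|k|).
$$

It follows that

$$
|k|\lesssim L^{-2},\qquad \theta\le X(\eta)\le L^{1/2}|k|^{3/2}\lesssim L^{-1/2}|k| . \tag{4.9}
$$

In particular, $\mathcal C$ is empty if $\theta\ge1$ and $L$ is large. Also $|k|^{2/3}\le Q\le|k|^{1/2}$, so $Q$ is small but much larger than $|k|\ge2\pi/\ell$.

Call $\eta'$ a *selected child* of $\eta$ if it replaces $(a,k)$ by $(b,q),(b,k-q)$ with $Q\le q\le2Q$. There are $\asymp\ell Q$ selected children. In each, both new particles have rates $\asymp|k|$, and $X(\eta')\asymp|k|$. Therefore

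$$
\sum_{\eta'\text{ selected}}\frac{|A(\eta',\eta)|^2}{X(\eta')}\gtrsim\varepsilon^2|k|Q=\Gamma(\eta)\ge\frac{X(\eta)}M . \tag{4.10}
$$

Let $\eta'$ be a selected child. We claim that every child of $\eta'$, and every parent of $\eta'$ other than $\eta$, has $X\gtrsim|k|$. There are two cases.

- The configuration retains one of the two new particles. Then $\Gamma\gtrsim|k|$. This covers every child, and every parent that does not merge these two particles with each other.
- The configuration merges the two new particles into $(a',k)$ with $a'\ne a$. Its value of $\Omega$ differs from $\Omega(\eta)$ by $(v_{a'}-v_a)k$. By (4.9), it has $|\Omega|\ge\nu|k|/2$.

This proves the claim. By (4.9), all these configurations, and $\eta'$ itself, have $X\ge L^{1/3}\theta$ when $L$ is large.

Put $\tilde u=\mathbf 1_{\{X\ge L^{1/3}\theta\}}|\Pi_{n+2}u|$, and let $|A|$ be the entrywise absolute value of $A$. Equation (4.3) at $\eta'$ gives

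$$
|A(\eta',\eta)\,u(\eta)|\lesssim|f(\eta')|+X(\eta')\,\tilde u(\eta')+(|A|\tilde u)(\eta')+(|A|^*\tilde u)(\eta').
$$

Square this, divide by $X(\eta')$, and sum over all $\eta\in\mathcal C$ and their selected children. Each $\eta'$ occurs a bounded number of times. By (4.10) and Lemma 4.2,

$$
M^{-1}\|\mathbf 1_{\mathcal C}u\|_X^2\lesssim\|f\|_{1/X}^2+\mathsf l\,y_{n+2}(L^{1/3}\theta)^2 .
$$

Adding the three contributions proves the lemma. $\square$

**Proof of Proposition 4.1.** We may assume that $\lambda$ is small, since otherwise (4.8) already gives (4.11) below. Put

$$
L=\lambda^{-\delta},\qquad j_*=\lceil3/\delta\rceil,\qquad \theta_j=\lambda L^{j/3},\qquad M_j=M_0^{4^j}\qquad(0\le j\le j_*),
$$

where $M_0$ is determined by $M_{j_*}=L^{1/2}$. Then $M_0$ is a fixed negative power of $\lambda$. We have $y_n(\theta_0)=y_n(0)$ and $\theta_{j_*}\ge1$.

Apply Lemma 4.3 successively with $(\theta,M)=(\theta_j,M_j)$, for $j=0,\dots,j_*$. Before step $j$, the accumulated factor is $\prod_{i<j}M_i^{1/2}=(M_j/M_0)^{1/6}$. Hence, for every $n$,

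$$
y_n(0)\lesssim\mathsf l^{(j_*+1)/2}\Big[L^2B+M_0^{-1/6}\,y_{n+2j_*+2}(0)\Big].
$$

Iterate this inequality $r$ times, with $r$ so large that $M_0^{-r/6}\le\lambda^2$. The number $r$ depends only on $\delta$, so the number of particles stays bounded. Estimating the last term by (4.8) gives

$$
y_n(0)\lesssim\lambda^{-3\delta}\big(\|u\|_D+\|f\|_{1/X}\big). \tag{4.11}
$$

Since $f=\Pi_nf$, the inequality in (4.3) gives $\|u\|_D^2\le\|f\|_{1/X}\,y_n(0)$. Together with (4.11), this yields $y_n(0)\lesssim\lambda^{-6\delta}\|f\|_{1/X}$. As $\delta$ is arbitrary, the proposition follows. $\square$

## 5. Proof of Theorem 2.2

Here $\varepsilon=1$. We apply Proposition 4.1 with an exponent $\delta'$ that is sufficiently small in terms of $\delta$ and $p$. Let $\eta_1$ be the configuration consisting of the single particle $(a,k)$. For $f=\hat\phi_a(k)$,

$$
u(\eta_1)=\int_0^\infty e^{-(\lambda+i\omega)t}S_a(k,t)\,dt .
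$$

By stationarity, there is a probability measure $\sigma$ on $\mathbb R$ with $e^{iv_akt}S_a(k,t)=\int e^{-ist}\sigma(ds)$.

### Proof of part (i)

Take $f=\hat\phi_a(k)$, $\lambda=|k|^{z_a-\delta}$ and $\omega=-v_ak$. Then $\Omega(\eta_1)=0$, so only cases (I) and (III) of Lemma 4.2 occur. They give $\|Af\|_{1/X}^2\lesssim\mathsf l\,|k|^{z_a}$. Also $\|f\|_{1/X}\le\lambda^{-1/2}$ and $|u(\eta_1)|\le1/\lambda$.

Equation (4.3) at $\eta_1$ and Proposition 4.1 give

$$
|1-\lambda u(\eta_1)|\le D_ak^2|u(\eta_1)|+\|Af\|_{1/X}\|\Pi_2u\|_X\lesssim|k|^\delta+\lambda^{-2\delta'}|k|^{\delta/2}.
$$

This tends to $0$ with $k$. For $t\le1/\lambda$,

$$
|e^{iv_akt}S_a(k,t)-1|^2\le\int\min\{4,s^2/\lambda^2\}\,\sigma(ds)\lesssim\int\frac{s^2}{\lambda^2+s^2}\,\sigma(ds)=1-\lambda\operatorname{Re}u(\eta_1).
$$

This proves (i).

### Proof of part (ii)

The lower bound follows from (i) with $\delta/2$ in place of $\delta$.

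For the upper bound, take $\lambda=|k|^p$. Proposition 4.1 gives, for every $\omega$,

$$
|u(\eta_1)|\lesssim\lambda^{-\delta'}/X(\eta_1)\le\lambda^{-\delta'}|k|^{-z_a}.
$$

The function $t\mapsto e^{-\lambda|t|}S_a(k,t)$ on $\mathbb R$ is positive definite and equals $1$ at $t=0$. Its Fourier transform is $2\operatorname{Re}u(\eta_1)$, which is therefore nonnegative with integral $2\pi$ in $\omega$. By Plancherel's identity,

$$
\int_0^\infty e^{-2\lambda t}|S_a(k,t)|^2\,dt\le\sup_\omega|u(\eta_1)|\lesssim|k|^{-z_a-p\delta'} .
$$

This proves (ii).

### Proof of part (iii)

Take $f=J_a$ and $\omega=0$, so that $\kappa_a(\lambda)=D_a+\langle f,u\rangle$. The coefficient of $f$ at $\{(b,q),(c,-q)\}$ is $2G_{abc}\ell^{-1/2}$, and all other coefficients vanish. By (4.6) and (1.2),

$$
\|f\|_{1/X}^2\lesssim\mathsf l+\sum_{b\in I_a}\lambda^{1/z_b-1}\lesssim\mathsf l\,\lambda^{z_a-2}.
$$

Proposition 4.1 gives the upper bound. If $I_a=\emptyset$, the lower bound follows from $\kappa_a\ge D_a$.

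Otherwise, choose $b\in I_a$ with $z_a=1+1/z_b$, and put $Q=\lambda^{(1+\delta)/z_b}$. Let $h$ be the restriction of $f$ to the configurations $\{(b,q),(b,-q)\}$ with $0<q\le Q$. Since $\ell Q\to\infty$ as $\lambda\to0$, we have $\|h\|^2\asymp Q$.

These configurations have no parents, because $0\notin\mathbb K$. On them, $\Omega=0$, $D\lesssim\lambda$, and both particles have rate at most $\lambda^{1+\delta}$. Lemma 4.2 and (4.7) give

$$
\|Ah\|_{1/X}^2\lesssim\mathsf l\,\lambda^{1+\delta}\|h\|^2 .
$$

Pairing (4.3) with $h$, we obtain

$$
\|h\|^2\lesssim\lambda\|h\|\,\|u\|+\|Ah\|_{1/X}\|\Pi_3u\|_X .
$$

By Proposition 4.1, the last term is

$$
\lesssim\lambda^{-2\delta'}\lambda^{\delta/2+1/(2z_b)}\|h\|\lesssim\lambda^{\delta/6-2\delta'}\|h\|^2 ,
$$

where we used $z_b\ge3/2$. It can be absorbed into the left-hand side. Hence $\lambda\|u\|\gtrsim\|h\|$, and the inequality in (4.3) gives

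$$
\kappa_a(\lambda)\ge\lambda\|u\|^2\gtrsim Q/\lambda=\lambda^{z_a-2+\delta/z_b}.
$$

This proves (iii). $\square$

## 6. Proof of Theorem 2.4

Write $(a_0,k_0)$ for the particle in the statement of the theorem, and $\eta_1$ for the corresponding configuration. Fix $\lambda'>0$ and take

$$
f=\hat\phi_{a_0}(k_0),\qquad \lambda=\lambda'\varepsilon^{g_{a_0}(m)},\qquad \omega=-v_{a_0}k_0,\qquad M=\varepsilon^{-1/4}.
$$

Constants may now depend on $m$ and $\lambda'$, and $\varepsilon$ is small. We have $\ell\ge1/\lambda$. Since $\lambda$ is comparable to a fixed power of $\varepsilon$, the loss in Proposition 4.1 is smaller than any negative power of $\varepsilon$.

### 6.1. Resonant transitions

We call the splitting of $(a,k)$ into $(b,q),(b,k-q)$ *resonant* if

$$
b\in I_a,\qquad\lambda\le|k|\le\varepsilon^2,\qquad |k|/M\le\max\{\gamma_b(q),\gamma_b(k-q)\}\le M|k| .
$$

For $|k|\le\varepsilon^2$, every mode has rate at most $\varepsilon^2|k|$ at wave number $k$. So, by (4.5), a resonant splitting has

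$$
\varepsilon^{-1/2}|k|\le|q|,\,|k-q|<1 .
$$

In particular the two new particles are distinct and have comparable rates.

A transition $\eta\to\eta'$ is *resonant* if its splitting is resonant and $X(\eta)\le M\gamma_a(k)$. In that case

$$
X(\eta)\le\varepsilon^{7/4}|k|,\qquad \gamma_b(q)\asymp\gamma_b(k-q)\gtrsim\varepsilon^{1/4}|k| . \tag{6.1}
$$

Let $R$ be the restriction of the matrix $A$ to the resonant transitions. On boundedly many particles,

$$
\|(A-R)w\|_{1/X}+\|(A-R)^*w\|_{1/X}\lesssim M^{-1/6}\|w\|_X . \tag{6.2}
$$

To see this, use Lemma 4.2. Cases (I) and (II) give $\rho\lesssim\varepsilon^2\mathsf l\,X(\eta)$. In case (III), a transition can fail to be resonant for three reasons.

- If $|k|>\varepsilon^2$, then $\rho\lesssim\varepsilon^2|k|^{3/2}\le\varepsilon k^2\le\varepsilon X(\eta)$.
- If $X(\eta)>M\gamma_a(k)$, then $\rho\lesssim X(\eta)/M$. This includes the case $|k|<\lambda$.
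- If the larger new rate lies outside the window, then $\rho\lesssim M^{-1/3}X(\eta)$.

### 6.2. The effective generator

Define

$$
\Sigma_a(k)=D_ak^2+\frac{2\varepsilon^2k^2}{\ell}\sum_{b\in I_a}G_{abb}^2\sum_{q\text{ resonant}}\frac1Z,\qquad Z=i(v_b-v_a)k+\Sigma_b(q)+\Sigma_b(k-q). \tag{6.3}
$$

The sum is empty unless $\lambda\le|k|\le\varepsilon^2$. Each step of the recursion multiplies the wave number by at least $\varepsilon^{-1/2}$. So the recursion terminates after a bounded number of steps. By induction over these steps,

$$
\operatorname{Re}\Sigma_a(k)\asymp|\Sigma_a(k)|\asymp\gamma_a(k)\qquad\text{for }|k|\ge\lambda. \tag{6.4}
$$

For $|k|>\varepsilon^2$ this holds because $\gamma_a(k)=k^2$. If (6.4) holds for the new particles, then

$$
\operatorname{Re}Z\asymp\gamma_b(q),\qquad |Z|\asymp|k|+\gamma_b(q). \tag{6.5}
$$

The upper bound in (6.4) then follows from (4.6) and (4.4). For the lower bound, all terms in (6.3) have positive real part. Keeping those with $\gamma_b^{-1}(|k|)\le q\le2\gamma_b^{-1}(|k|)$ and using (4.4) gives the claim.

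Let $H$ be multiplication by

$$
H(\eta)=\lambda+i\Omega(\eta)+\sum_{(a,k)\in\eta}\Sigma_a(k).
$$

Particles with $|k|<\lambda$ have rate at most $\lambda$. So (6.4) gives $\operatorname{Re}H\asymp\Gamma$ and $|H|\asymp X$.

**Lemma 6.1.** *The matrix $R^*H^{-1}R$ is diagonal, and*

$$
|D+i\Omega+R^*H^{-1}R-H|\lesssim X/M .
$$

*Moreover, $(R^*H^{-1})^{j_1}=0$ for some $j_1$ independent of $\varepsilon$.*

*Proof.* Each $\eta'$ has at most one resonant parent. Indeed, by (6.1), the two new particles must be the two particles of $\eta'$ with the largest rates. This determines $k$. The mode $a$ is then determined by the condition $|\Omega(\eta)|\le\varepsilon^{7/4}|k|$, since changing $a$ changes $\Omega(\eta)$ by at least $\nu|k|$. Hence $R^*H^{-1}R$ is diagonal.

For a resonant transition, $H(\eta')=Z+H(\eta)-\Sigma_a(k)$. By (6.1) and (6.5), $H(\eta')=Z(1+O(\varepsilon))$. The new particles are distinct and absent from $\eta$, so (4.2) applies. Each child arises from two values of $q$.

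It follows that each particle $(a,k)\in\eta$ with $X(\eta)\le M\gamma_a(k)$ contributes

$$
\Sigma_a(k)-D_ak^2+O(\varepsilon\gamma_a(k))
$$

to $R^*H^{-1}R$ at $\eta$. The other particles contribute nothing, and for them $|\Sigma_a(k)-D_ak^2|\lesssim X(\eta)/M$. This proves the estimate.

By (6.1), $\Gamma$ increases by a factor $\gtrsim\varepsilon^{-3/2}$ in each resonant transition. The parent of such a transition has $\lambda\le\Gamma\le1$. Hence chains of resonant transitions have bounded length, which proves the last claim. $\square$

Put $r=Hu+Ru-f$. Since $f$ is supported on a one-particle configuration, $R^*H^{-1}f=0$. Therefore

$$
R^*u=R^*H^{-1}r-R^*H^{-1}Ru .
$$

Insert this in (4.3), and use (6.2) and Lemma 6.1. We obtain

$$
r=R^*H^{-1}r+E,\qquad \|\Pi_nE\|_{1/X}\lesssim M^{-1/6}\|\Pi_{n+1}u\|_X\quad\text{for each }n.
$$

Thus $r=\sum_{j<j_1}(R^*H^{-1})^jE$. On boundedly many particles, $R^*H^{-1}$ has norm $\lesssim\mathsf l^{1/2}$ for $\|\cdot\|_{1/X}$. By Proposition 4.1,

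$$
\|\Pi_1r\|_{1/X}\lesssim M^{-1/7}\|f\|_{1/X}.
$$

Since $\|f\|_{1/X}=X(\eta_1)^{-1/2}$, this gives $|r(\eta_1)|\lesssim M^{-1/7}$. Also $(Ru)(\eta_1)=0$ and $\Omega(\eta_1)=0$. We conclude that

$$
\big(\lambda+\Sigma_{a_0}(k_0)\big)\int_0^\infty e^{-\lambda t}e^{iv_{a_0}k_0t}S_{a_0}(k_0,t)\,dt\longrightarrow1 . \tag{6.6}
$$

### 6.3. Identification of the limit

**Lemma 6.2.** *Suppose that $x\in(0,m]$ has a depth for mode $a$, and that $k\in\mathbb K$ satisfies $\varepsilon^{-x}k\to\xi\ne0$. Then $\varepsilon^{-g_a(x)}\Sigma_a(k)\to\psi_{a,x}(\xi)$.*

*Proof.* We use induction on the depth. By (6.5) and (4.6), mode $b$ contributes $O(\varepsilon^{2+x+g_b^{-1}(x)})$ to (6.3). So only the terms that attain the minimum in (2.3) survive. This settles depth $0$.

Suppose the depth is $j+1$. Then $4<x\le m<g_{a_0}(m)$, so $\lambda\le|k|\le\varepsilon^2$. Let $b$ be a minimizing mode. Put $x'=g_b^{-1}(x)<x$ and $q=\varepsilon^{x'}\zeta$.

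The mesh of the variable $\zeta$ tends to $0$. Along any sequence with $\zeta$ converging to a nonzero limit, the splitting is eventually resonant, and $\varepsilon^{-x'}(k-q)+\zeta\to0$. By the induction hypothesis,

$$
\varepsilon^{-x}Z\longrightarrow i(v_b-v_a)\xi+2\operatorname{Re}\psi_{b,x'}(1)\,|\zeta|^\beta,\qquad\beta=r_j .
$$

By (6.5) and (4.5),

$$
\varepsilon^{-x}|Z|\gtrsim|\xi|+\min\{|\zeta|^{3/2},\zeta^2\}.
$$

So dominated convergence applies to the Riemann sums in (6.3). Since $g_a(x)=2+x+x'$, the contribution of $b$ to $\varepsilon^{-g_a(x)}\Sigma_a(k)$ tends to

$$
2G_{abb}^2\,\xi^2\int_{\mathbb R}\frac{d\zeta}{2\pi}\,\frac1{i(v_b-v_a)\xi+2\operatorname{Re}\psi_{b,x'}(1)\,|\zeta|^\beta}.
$$

For $C>0$ and $s\notin(-\infty,0]$,

$$
\int_{\mathbb R}\frac{d\zeta}{2\pi}\,\frac1{s+C|\zeta|^\beta}=\frac{C^{-1/\beta}s^{1/\beta-1}}{\beta\sin(\pi/\beta)} .
$$

This gives (2.4). $\square$

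We can now finish the proof. Let

$$
F_\varepsilon(\tau)=e^{iv_{a_0}k_0t}S_{a_0}(k_0,t),\qquad t=\varepsilon^{-g_{a_0}(m)}\tau .
$$

By (6.6) and Lemma 6.2, for every $\lambda'>0$,

$$
\int_0^\infty e^{-\lambda'\tau}F_\varepsilon(\tau)\,d\tau\longrightarrow\frac1{\lambda'+\psi_{a_0,m}(\xi)} .
$$

Each $F_\varepsilon$ is the characteristic function of a probability measure. The display says that the Stieltjes transforms of these measures converge, on a half-line, to that of a Cauchy law. Hence the measures converge weakly, and $F_\varepsilon(\tau)\to e^{-\tau\psi_{a_0,m}(\xi)}$ locally uniformly in $\tau\ge0$. The last assertions of Theorem 2.4 follow from Lemma 2.3. $\square$
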